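\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
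\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\Fuk}{\mathsf{Fuk}}\newcommand{\Fil}{\mathbf F}\newcommand{\del}{\partial}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{Cone}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Kin}{Kin}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Spectral networks and the s-dot construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gluing copies of the s-dot construction of a stable $\infty$-category $\cC$ over a surface produces the Fukaya category of the surface with coefficients in $\cC$. Kontsevich and Haiden--Katzarkov--Simpson predicted a Thomas--Yau correspondence for this category: its semistable objects should be those that can be drawn as spectral networks, which are finite graphs labeled by semistable objects of $\cC$. We prove the exact, constant-coefficient form of this prediction for every $\cC$, every stability condition on $\cC$, and every flat surface glued from half-planes and finitely many strips.

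The main step is a regularity theorem for harmonic paths in the space of filtrations of an object.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Waldhausen's s-dot construction gives a way to draw objects of a category on a surface. Fix a stable $\infty$-category $\cC$. An object of $s_n\cC$ is an $n$-step filtration. Because $s_\bullet\cC$ is paracyclic, one may picture it as a vertex with $n+1$ edges, labeled by the graded pieces and the total object. Gluing such vertices along a ribbon graph in a surface $X$ yields the Fukaya category of $X$ with coefficients in $\cC$~\cite{DK,Lurie}. Tanaka~\cite{Tanaka} encoded semiparacyclic structures as sheaves on a stack, with a view to the case where $\cC$ is the Fukaya category of a Weinstein manifold $M$. In his picture a vertex is a Lagrangian cobordism with $n+1$ ends, and the glued category is the Fukaya category of $M\times X$.

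The 2-Segal property lets one change the graph without changing the category. So an object has many drawings, and one may ask whether it has a best one. For smooth Lagrangians this is the question of Thomas and Yau~\cite{TY}, who predicted that a stable Lagrangian has a special Lagrangian representative.

Suppose that $X$ is flat and that $\cC$ has a Bridgeland stability condition. The role of special Lagrangians is then played by \emph{spectral networks}. These are finite graphs of straight segments, each labeled by a semistable object of $\cC$, such that the phase of the label plus the angle of the segment is constant. Following a proposal of Kontsevich, Haiden, Katzarkov and Simpson conjectured that the objects represented by spectral networks are the semistable objects of a stability condition~\cite[Conjecture~1.1]{HKS}.

The purpose of this paper is to prove this in the exact setting with constant coefficients. We work with \emph{striped} surfaces (Definition~\ref{def:striped}). After a generic rotation, these include convex polygons and all meromorphic quadratic differentials with a marked point and a pole of order at least two.

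\begin{theorem}\label{thm:main}
Let $X$ be a striped surface, and let $\cC$ be any small stable $\infty$-category with any stability condition. Then $\Fuk(X;\cC)$ has a stability condition, with central charge~\eqref{eq:ZX}, for which the following are equivalent for every non-zero object $E$:
\begin{enumerate}
\item $E$ is semistable of phase $\phi$.
\item $E$ is represented by a finite spectral network of phase $\phi$ (Definition~\ref{def:network}).
\end{enumerate}
The weighted graph underlying the network is determined by $E$.
\end{theorem}

For a disk this is a statement about the s-dot construction itself.

\begin{cor}\label{cor:disk}
Let $\Pi\subset\CC$ be a convex polygon with $n+1$ vertices having distinct real parts. A stability condition on $\cC$ induces one on $s_n\cC$ whose semistable objects are those represented by finite spectral networks inside $\Pi$.
\end{cor}

\begin{remark}
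Let $\cC$ be the partially wrapped Fukaya category of a stopped Weinstein domain $M$. A Lagrangian cobordism in $M\times D^2$ with $n+1$ ends defines an object of $s_n\cC$; see~\cite[Section~1.2]{Tanaka}. If $\cC$ has a stability condition, Corollary~\ref{cor:disk} filters this object canonically by spectral networks. We do not claim that the networks can be smoothed.
\end{remark}

\begin{warning}\label{warn:scope}
Theorem~\ref{thm:main} is not the whole conjecture of~\cite{HKS}. That conjecture lets the stability condition on $\cC$ vary holomorphically over $X$, and it concerns all objects over the Novikov field. We treat neither varying families, nor non-exact objects, nor surfaces of finite area without boundary. We also model an exact brane by a family of filtrations, as in microlocal sheaf theory~\cite{Tamarkin,STZ}, where~\cite{HKS} uses Maurer--Cartan elements of a curved $A_\infty$-category. We do not construct a functor between the two models.
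\end{warning}

\subsection{Relation to earlier work}

Spectral networks come from the finite webs of Gaiotto, Moore and Neitzke~\cite{GMN}. With trivial coefficients they are geodesics, and the correspondence is a theorem of Haiden, Katzarkov and Kontsevich~\cite{HKK}. With non-trivial coefficients, the cases we know of are those in~\cite{HKS}: the category $D^b(A_2)$ over a triangle and over a regular hexagon, both treated over the Novikov field by explicit construction. The existence of finite representatives in general is discussed as an open problem by Haiden, Katzarkov, Kontsevich and Pandit~\cite[Section~1.5]{HKKP}.

The new content of Theorem~\ref{thm:main} is the implication $(1)\Rightarrow(2)$. The uniqueness statement is the counterpart in our model of~\cite[Theorem~1.2]{HKS}. Stability conditions of product type were constructed by Y.~Liu for products with a curve~\cite{Liu}, and by Aravena, P.~Liu and Tevelev for the tensor product of a smooth and proper category with $D^b(A_n)$~\cite{ALT}. Section~\ref{sec:stability} gives a short construction in the form we need, but we do not present the bare existence of a stability condition as a contribution.

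Our method borrows several ideas. Finding a canonical representative by minimizing a convex functional goes back to Kempf--Ness and Donaldson, and to Solomon~\cite{Solomon} for Lagrangians. Harmonic norms on quiver representations, and the expectation that networks are described by harmonic paths, appear in~\cite{HKKP}. The geometry of the space of filtrations is taken from Cornut~\cite{Cornut}. The function $\Phi$ of Lemma~\ref{lem:Phi} is modeled on Glimm's interaction potential~\cite{Glimm}.

\subsection{Proof outline}

A striped surface is a union of vertical strips and half-planes, and an object $E$ assigns an object $E_v\in\cC$ to each strip. A brane representing $E$ is a family of $\RR$-filtrations of $E_v$, parametrized by the horizontal coordinate $x$. If $t(x)$ is a jump of this family, the curve $y=t'(x)$ is an edge, labeled by the corresponding graded piece (Section~\ref{sec:branes}).

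Semistability of $E$ is a slope inequality for subobjects (Section~\ref{sec:stability}). When the central charge is discrete, this inequality guarantees that a certain convex energy attains its minimum on the space of all continuous families of filtrations (Section~\ref{sec:energy}).

The difficulty is that a minimizer could change its flag infinitely often. We exclude this by induction on the rank (Section~\ref{sec:regularity}). Vertices can accumulate only where all the jumps collide with the same velocity. There we use a non-negative convex function $\Phi$, whose slope is an integer and increases at every vertex.

For a general stability condition the space of filtrations need not be complete. In Section~\ref{sec:general} we approximate by discrete stability conditions, bound the complexity of the resulting networks, and pass to the limit within one combinatorial type.

\subsection{Conventions and recollections}

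\begin{convention}[Stability conditions]
A stability condition $\sigma=(Z,\cP)$ is taken with respect to a homomorphism $A\mapsto[A]$ from $K_0$ to a normed lattice $\Lambda$ of finite rank. It satisfies the support property: $\|[A]\|\le C|Z(A)|$ for all semistable $A$. The distance $d(\cP,\cQ)$ between two slicings is the infimum of the $\epsilon$ such that $\cQ(\phi)\subset\cP[\phi-\epsilon,\phi+\epsilon]$ for all $\phi$. It is symmetric~\cite[Lemma~6.1]{Br07}. We use two standard facts.
\begin{enumerate}[(S1)]
\item If $0<\epsilon<1/8$ and $\|Z'-Z\|<\sin(\pi\epsilon)/C$, then there is a stability condition $(Z',\cP')$ with $d(\cP,\cP')<\epsilon$. See \cite[Theorem~7.1]{Br07}, \cite[Lemma~4.5]{Br08} and \cite[Appendix~B]{BM}.
\item Each $\cP(\phi)$ is abelian of finite length, and a stable object remains stable under small deformations~\cite[Proposition~3.3]{BM}.
\end{enumerate}
From now on we fix $\cC$ and $\sigma=(Z,\cP)$.
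\end{convention}

\begin{convention}[Abel summation]
By \emph{Abel summation} we mean the following fact. If $t_1\ge\dots\ge t_m$, and if $c_1,\dots,c_m$ have sum zero and non-negative partial sums $c_1+\dots+c_a$, then $\sum t_ac_a\ge0$.
\end{convention}

\section{Striped surfaces and their Fukaya categories}

\begin{defn}\label{def:striped}
Take a finite non-empty set $V$ and numbers $z_v=r_v+iu_v$ with $r_v>0$. Consider the vertical strips
\[
X_v=\{z=x+iy : x\in I_v\},\qquad I_v=[-r_v/2,r_v/2],\qquad v\in V,
\]
together with at most countably many half-planes $\{x\ge0\}$. A \emph{side} is a boundary line of one of these pieces. Each side $h$ has a coordinate $\zeta_h$ in which it is the imaginary axis and the piece lies to its right. Namely, $\zeta_h=z$ for a half-plane and $\zeta_h=z_v/2\pm z$ for a strip.

Given a permutation $h\mapsto h^+$ of the sides, glue the point $\zeta_h=is$ to the point $\zeta_{h^+}=-is$ for all $s\ge0$. The result $X$ is a \emph{striped surface}. The images of the points $\zeta_h=0$ are its \emph{marked points}.
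\end{defn}

A marked point corresponds to an orbit of sides. Its cone angle is $\pi$ times the size of the orbit, and may be infinite. Away from the marked points $X$ is flat, with transition maps $z\mapsto\pm z+c$.

\begin{example}
Take a meromorphic quadratic differential on a compact connected Riemann surface, with a pole of order at least two. Mark a non-empty finite set of points, consisting of the zeros, the simple poles, and possibly some regular points. After a generic rotation there are no vertical saddle connections, and the vertical rays from the marked points cut the surface into strips and half-planes~\cite[Section~3]{BS}. Marked points of infinite angle arise from the exponential singularities of~\cite{HKK}.
\end{example}

\begin{defn}
For a marked point $p$, consider the category whose objects are a zero object and the sides at $p$, and whose only non-zero, non-identity morphisms are arrows $\delta:h\to h^+$. Thus $\delta\delta=0$. A \emph{complex at $p$} is a functor from this category to $\cC$ sending the zero object and all sides of half-planes to zero.

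An object $E$ of $\Fuk(X;\cC)$ consists of objects $E_v\in\cC$ for $v\in V$, a complex $E_p$ at each marked point, and an equivalence $E_p(h)\simeq E_v$ for each side $h$ of each strip $X_v$. This is a limit of stable $\infty$-categories, hence stable. We give it the lattice $\Lambda^V$ and the central charge
\begin{equation}\label{eq:ZX}
Z_X(E)=\sum_{v\in V}z_v\,Z(E_v).
\end{equation}
\end{defn}

\begin{remark}
Bounded coherent complexes are equivalent to finite filtered objects~\cite{Ariotta}. So if $p$ has infinite angle and meets $m$ sides of strips, the complexes at $p$ form $s_m\cC$. When all marked points have infinite angle, $\Fuk(X;\cC)$ is therefore glued from s-dot constructions as in~\cite[Section~1.3]{Tanaka}. The ribbon graph has one edge across each strip and one external leg at each marked point. A marked point of finite angle plays the role of a puncture.
\end{remark}

\begin{example}[Polygons]\label{ex:polygon}
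Let $p_0,\dots,p_n$ be the vertices of a convex polygon $\Pi$, with increasing real parts. Take the $n$ vertical strips between them, so that $z_v=p_v-p_{v-1}$. Glue consecutive strips along the vertical ray from $p_v$ that enters $\Pi$, and attach an infinite chain of half-planes to every other ray. A complex at $p_v$, for $0<v<n$, is a single morphism. So $\Fuk(X;\cC)$ consists of the representations in $\cC$ of a quiver of type $A_n$. By reflection functors~\cite{GS} it is equivalent to $s_n\cC$.
\end{example}

\section{Branes and spectral networks}\label{sec:branes}

\subsection{Branes}

\begin{notation}
A \emph{flag} in $U\in\cC$ is a simplex $0=F_0\to F_1\to\dots\to F_m=U$ of $s_\bullet\cC$ whose cones $A_a=F_a/F_{a-1}$ are non-zero. Given also real numbers $t_1\ge\dots\ge t_m$, put $F^{\ge t}=F_k$, where $k$ is the number of $a$ with $t_a\ge t$. A diagram $t\mapsto F^{\ge t}$ obtained this way is a \emph{filtration} of $U$. We write $\gr^tF=F^{\ge t}/F^{>t}$, and we call the $t_a$ its \emph{jumps}.
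\end{notation}

\begin{defn}\label{def:brane}
A \emph{brane representing} $E\in\Fuk(X;\cC)$ consists of the following data.
\begin{enumerate}[(B1)]
\item A finite subdivision of each $I_v$ and, on each closed subinterval, a flag in $E_v$ and polynomials $t_1(x)\ge\dots\ge t_m(x)$. These define a filtration $F_v(x)$ for each $x$ in the subinterval.
\item At each interior subdivision point, an equivalence between the two resulting filtrations of $E_v$.
\item At each marked point $p$, a lift of $E_p$ to a complex of filtered objects whose terms are the filtrations $F_v(\pm r_v/2)$.
\end{enumerate}
A \emph{sheet} is an index $a$ over one subinterval. Its \emph{edge} is the arc $y=t_a'(x)$ in $X_v$, and the \emph{label} of this edge is $A_a$.
\end{defn}

So $t_a$ is a primitive of $y\,dx$ along its edge, and in this sense a brane is exact. A brane may also have vertical edges, which we now describe.

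\begin{construction}[Junctions]
A \emph{junction} is either a marked point or the vertical line $x=x_0$ through an interior subdivision point. We regard such a line as having two sides, with coordinates $\zeta=\pm(z-x_0)$. They are exchanged by $h\mapsto h^+$, and both maps $\delta$ are the identity.

Suppose the sheet $a$ ends at a junction on the side $h$. Let $\del t_a$ be the derivative of $t_a$ there, in the direction pointing into the subinterval. The \emph{height} of this end is the value of $\im\zeta_h$ at the endpoint of the edge:
\begin{equation}\label{eq:height}
\eta_a=\del t_a\quad\text{at a line},\qquad \eta_a=\del t_a+u_v/2\quad\text{at a marked point}.
\end{equation}
Fix a \emph{level} $t\in\RR$. Let $G_h$ be $\gr^t$ of the filtration at the junction on the side $h$, so that we have maps $\delta:G_h\to G_{h^+}$. The object $G_h$ is filtered by the sheets whose value at the junction is $t$. Their heights weakly decrease with $a$, so they define a filtration $G_h^{\ge s}$. For $s>0$ such that neither $s$ nor $-s$ is a height, put
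\begin{equation}\label{eq:T}
T_h(t,s)=\cone\bigl(G_h^{\ge s}\xrightarrow{\ \delta\ }G_{h^+}/G_{h^+}^{\ge-s}\bigr).
\end{equation}
This is locally constant in $s$ and vanishes for large $s$. Each interval of $s$ on which it is non-zero gives a \emph{vertical edge} $\{\zeta_h=is\}$ with label $T_h(t,s)$.
\end{construction}

At a line, \eqref{eq:T} makes sense for $s<0$ too, and $T_h(t,-s)\simeq T_{h^+}(t,s)$. Indeed, both are the cone of $G_h^{\ge-s}\oplus G_{h^+}^{\ge s}\to G_h$. So the point $\zeta=0$ of a line plays no special role.

\begin{remark}
The objects $F_v^{\ge t}(x)$ are the generic stalks of a constructible $\cC$-valued sheaf on the $(x,t)$-plane. The edges are the projection of its microsupport, and the labels are its microstalks; compare~\cite{Tamarkin,STZ}. We will not use this description.
\end{remark}

\begin{remark}[Vertices are simplices]\label{rem:vertex}
Let $\zeta_h=is$ be an unmarked point on a junction, and fix a level $t$. The three maps
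\[
G_h^{>s}\to G_h^{\ge s}\to G_{h^+}/G_{h^+}^{>-s}\to G_{h^+}/G_{h^+}^{\ge-s}
\]
have cones $\gr^sG_h$, $T_h(t,s-\epsilon)$ and $\gr^{-s}G_{h^+}[1]$, for small $\epsilon>0$. Their composite has cone $T_h(t,s+\epsilon)$. Refining by the sheets, we obtain a simplex of $s_\bullet\cC$ whose graded pieces and total object are, up to shift, the labels of the edges at this point. So a brane is a drawing of the kind described in the introduction. In particular,
\begin{equation}\label{eq:vertex}
[\gr^sG_h]+[T_h(t,s-\epsilon)]=[\gr^{-s}G_{h^+}]+[T_h(t,s+\epsilon)].
\end{equation}
\end{remark}

\subsection{Spectral networks}

The \emph{angle} of the edge of a sheet is the number $\theta\in(-\frac12,\frac12)$ with $\tan\pi\theta=t_a''$. The angle of a vertical edge is $\theta=-\frac12$.

\begin{defn}\label{def:network}
A brane is a \emph{spectral network of phase $\phi$} if every edge is straight and every edge of angle $\theta$ has its label in $\cP(\phi-\theta)$. An edge with label $A$ has \emph{weight} $|Z(A)|$. The \emph{weighted graph} of the network is the union of its edges, with weights added where edges overlap.
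\end{defn}

\begin{example}
Let $\Pi$ be the triangle with vertices $-1$, $ic$, $1$, and let $\cC$ be the derived category of a smooth projective curve, with $Z=-\deg+i\operatorname{rk}$. Let $E$ be a non-zero map $L_1\to L_2$ of line bundles of degrees $-k$ and $k$, where $0<k<c$. Then $E$ is represented by a tripod of phase $\frac12$ centered at $ik$. Its legs to $-1$ and $1$ are sheets labeled $L_1$ and $L_2$. Its vertical leg is labeled by the torsion sheaf $L_2/L_1$.
\end{example}

We record two identities. Write $\Delta x_a+i\Delta y_a$ for the displacement along the edge of a sheet, with $\Delta x_a>0$. Then $-\Delta y_a$ is the sum of $\del t_a$ over the two ends. Suppose that quantities $c_a$ are attached to the sheets, with the same sum $c_v$ over every subinterval of $I_v$. By~\eqref{eq:height},
\begin{equation}\label{eq:telescope}
\sum_{\text{sheets}}\Delta y_a\,c_a=\sum_vu_vc_v-\sum_{\text{ends of sheets}}\eta_ac_a .
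\end{equation}
Next fix a junction and a level $t$. Integrating the classes in~\eqref{eq:T} gives
\begin{equation}\label{eq:integral}
\sum_{\text{ends at level }t}\eta_a[A_a]=-\sum_h\int_0^\infty[T_h(t,s)]\,ds .
\end{equation}

\begin{lemma}\label{lem:length}
A spectral network representing $E$ has total weighted length $|Z_X(E)|$. At each unmarked point it is in equilibrium: the outgoing unit tangent vectors, multiplied by the weights, sum to zero.
\end{lemma}

\begin{proof}
Give an edge of length $\ell$, angle $\theta$ and label $A$ the charge $\ell e^{i\pi\theta}Z(A)=e^{i\pi\phi}\ell|Z(A)|$. By~\eqref{eq:telescope} the sheets have total charge $Z_X(E)-i\sum\eta_aZ(A_a)$. By~\eqref{eq:integral} the vertical edges have total charge $i\sum\eta_aZ(A_a)$. This proves the first claim.

For the second, work in the coordinate $\zeta_{h^+}$ near the point of Remark~\ref{rem:vertex}. The edges on the left of~\eqref{eq:vertex} arrive in the direction $e^{i\pi\theta}$, and those on the right leave in that direction. Since $|Z(A)|e^{i\pi\theta}=e^{i\pi\phi}\overline{Z(A)}$, the claim follows by applying $\overline Z$ to~\eqref{eq:vertex}.
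\end{proof}

\section{The stability condition}\label{sec:stability}

Every t-structure on $\cC$ induces one on $\Fuk(X;\cC)$, with truncations computed termwise. Hence the categories
\[
\widetilde\cP(\phi)=\{E : E_v\in\cP(\phi)\text{ for all }v\}
\]
form a slicing. We call a stability condition $(Z_X,\cQ)$ \emph{adapted} if $d(\widetilde\cP,\cQ)<\frac12$. Our goal in this section is to describe its semistable objects and to prove the following.

\begin{prop}\label{prop:adapted}
An adapted stability condition exists.
\end{prop}

\begin{convention}[Phase one half]\label{conv:half}
Rotating $\sigma$ rotates adapted stability conditions and shifts the phases of spectral networks. So when studying a single phase $\phi$, we may and do assume that $\phi=\frac12$.

Write $Z=-D+iR$ and $\mu=D/R$. We call these the degree, the rank and the slope. Let $\cA=\cP(0,1]$. An object of $\cA$ is \emph{torsion} if it lies in $\cP(1)$, which means that its rank is zero. It is \emph{torsion-free} if it lies in $\cP(0,1)$. A non-zero torsion object has positive degree, and subobjects of torsion-free objects are torsion-free. A subobject is \emph{saturated} if the quotient is torsion-free.

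Let $\cB=\widetilde\cP(0,1]$. This is the ordinary abelian category of diagrams with values in $\cA$. Put
\[
\Theta(E)=-\re Z_X(E)=\sum_v\bigl(r_vD(E_v)+u_vR(E_v)\bigr).
\]
As in King's theory~\cite{King}, we call $E\in\cB$ \emph{$\Theta$-semistable} if $\Theta(E)=0$ and $\Theta(K)\le0$ for every subobject $K$.
\end{convention}

\begin{lemma}\label{lem:king}
If $(Z_X,\cQ)$ is adapted, then $\cQ(\frac12)$ consists of the $\Theta$-semistable objects. For such an object every $E_v$ is torsion-free.
\end{lemma}

\begin{proof}
We have $\cQ(\frac12)\subset\widetilde\cP(0,1)$ and $\cB\subset\cQ(-\frac12,\frac32)$. On non-zero objects of $\cQ(\psi)$, the function $\Theta$ is negative if $-\frac12<\psi<\frac12$ and positive if $\frac12<\psi<\frac32$.

Let $E\in\cQ(\frac12)$ and $K\subset E$. The triangle $(E/K)[-1]\to K\to E$ shows that $K\in\cQ(-\frac12,\frac12]$. Thus $\Theta(K)\le0$.

Conversely, let $E$ be $\Theta$-semistable, and take the triangle $E_+\to E\to E_-$ with $E_+\in\cQ(>\frac12)$ and $E_-\in\cQ(\le\frac12)$. Then $E_+\in\widetilde\cP(>0)$ and $E_-\in\widetilde\cP(<1)$. Rotating the triangle shows that both lie in $\cB$. So $E_+$ is a subobject, and $\Theta(E_+)\le0$ forces $E_+=0$. Now $\Theta(E)=0$ forces $E\in\cQ(\frac12)$.
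\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adapted}]
Replace each $u_v$ by $\lambda u_v$, with $0\le\lambda\le1$. This does not change the category. For $\lambda=0$ the slicing $\widetilde\cP$ itself gives an adapted stability condition.

Suppose $(Z_X,\cQ)$ is adapted for some $\lambda$, and let $E\in\cQ(\frac12)$. Let $E^\mu$ be its Harder--Narasimhan factors for $\widetilde\cP$, indexed by slope. Then
\[
\Theta(E^\mu)=\sum_v(r_v\mu+\lambda u_v)R(E_v^\mu).
\]
By Lemma~\ref{lem:king}, this is $\le0$ for the largest $\mu$ and $\ge0$ for the smallest. So all the slopes satisfy $|\mu|\le\max_v|u_v|/r_v$. Abel summation gives $\sum\mu\,\Theta(E^\mu)\le0$, and therefore
\[
|Z_X(E)|=\im Z_X(E)=\sum_{\mu,v}r_v(1+\mu^2)R(E_v^\mu)-\sum_\mu\mu\,\Theta(E^\mu)\ \ge\ \sum_{\mu,v}r_v|Z(E_v^\mu)|.
\]
The same argument applies to every phase. Thus $d(\widetilde\cP,\cQ)\le\max_v|\arg z_v|/\pi<\frac12$, and the support property holds with a constant independent of $\lambda$. By (S1) we can increase $\lambda$ by a fixed amount and remain adapted. After finitely many steps we reach $\lambda=1$.
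\end{proof}

\section{Some facts about spectral networks}

\subsection{Balanced junctions}

Call a brane \emph{torsion-free} if the labels of its sheets are torsion-free. Its flags are then chains of saturated subobjects in $\cA$, and (B2) and (B3) become conditions: the filtrations agree at subdivision points, and each $\delta$ preserves the filtrations. Such a brane is \emph{balanced} at a junction if all the objects $T_h(t,s)$ there are torsion. Thus a spectral network of phase $\frac12$ is a torsion-free brane which is balanced at every junction and whose sheets satisfy
\begin{equation}\label{eq:parabola}
A_a\text{ is semistable},\qquad t_a''=-\mu(A_a).
\end{equation}
We abbreviate $R_a=R(A_a)$, $D_a=D(A_a)$ and $\mu_a=\mu(A_a)$.

\begin{notation}
Fix a junction and a level of a torsion-free brane. A \emph{subcomplex} $K\subset G$ is a family of subobjects $K_h\subset G_h$ with $\delta K_h\subset K_{h^+}$. It induces a subobject $K_a\subset A_a$ for each end of a sheet at this level, and we put
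\[
w(K)=\sum_a\eta_aR(K_a).
\]
The saturation of a subcomplex is a subcomplex with the same value of $w$.
\end{notation}

\begin{lemma}\label{lem:balanced}
A torsion-free brane is balanced at a junction if and only if, at every level, $w(G)=0$ and $w(K)\le0$ for every subcomplex $K$.
\end{lemma}

\begin{proof}
Consider the maps
\[
f^K_{h,s}:K_h\cap G_h^{\ge s}\longrightarrow K_{h^+}/(K_{h^+}\cap G_{h^+}^{\ge-s}).
\]
The brane is balanced exactly when every $f^G_{h,s}$ is injective with cokernel of rank zero. The computation of~\eqref{eq:integral} gives
\begin{equation}\label{eq:w}
w(K)=\sum_h\int_0^\infty\bigl(R(\ker f^K_{h,s})-R(\coker f^K_{h,s})\bigr)\,ds .
\end{equation}
If $f^G_{h,s}$ is injective then so is $f^K_{h,s}$. This proves ``only if.''

Conversely, suppose that $N=\ker f^G_{h,s}$ is non-zero, so that $R(N)>0$. Together $N$ and $\delta N$ span a subcomplex $K$ of total rank at most $2R(N)$. All heights occurring in $K$ exceed $-s$, and those exceeding $s$ account for rank at least $R(N)$. Hence $w(K)>0$, a contradiction. So all $f^G_{h,s}$ are injective. By~\eqref{eq:w} and $w(G)=0$, their cokernels have rank zero.
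\end{proof}

\begin{prop}\label{prop:easy}
An object represented by a spectral network of phase $\frac12$ is $\Theta$-semistable.
\end{prop}

\begin{proof}
The object $E$ lies in $\cB$. A subobject $K\subset E$ induces subobjects $K_a\subset A_a$, and a subcomplex $\gr^tK$ at each junction and level. By~\eqref{eq:parabola}, $D(K_a)\le-t_a''R(K_a)$. Using~\eqref{eq:telescope},
\[
\sum_vr_vD(K_v)=\sum_a\Delta x_aD(K_a)\le-\sum_a\Delta y_aR(K_a)=-\sum_vu_vR(K_v)+\sum_{\text{junctions},\,t}w(\gr^tK).
\]
So $\Theta(K)\le0$ by Lemma~\ref{lem:balanced}. For $K=E$ all the inequalities are equalities.
\end{proof}

\begin{prop}\label{prop:unique}
Two spectral networks of phase $\frac12$ representing the same object have the same weighted graph.
\end{prop}

\begin{proof}
Pass to a common subdivision. Index the sheets of the first network $F$ by $a$ and those of the second by $b$. Over a subinterval, let $R_{ab}$ be the rank of the $(a,b)$-bigraded piece of $E_v$, and put $f=\frac12\sum R_{ab}(t_a-t_b)^2$. Then
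\[
f''=\sum R_{ab}(t_a'-t_b')^2+\sum R_{ab}t_a(\mu_b-\mu_a)+\sum R_{ab}t_b(\mu_a-\mu_b).
\]
For a step $K$ of the first flag we have $D(K)\le\sum_b\mu_bR(K_b)$, with equality when $K=E_v$. By Abel summation the second sum is non-negative. By symmetry so is the third.

At a junction, the inward derivatives of $f$ add up to $\sum R_{ab}(t_a-t_b)(\eta_a-\eta_b)$. Here $\sum R_{ab}t_a\eta_a=0$, because $w(G)=0$ at each level. Also $\sum R_{ab}t_a\eta_b\le0$, by Abel summation and Lemma~\ref{lem:balanced} applied to the subcomplexes which the $F^{\ge t}$ induce in the second network. The other two terms are symmetric. So the inward derivatives have non-negative sum, and the total integral of $f''$ is at most zero.

It follows that $t_a'=t_b'$ whenever $R_{ab}>0$. Since the weight of a sheet is $R_a\sqrt{1+\mu_a^2}$, the non-vertical parts of the two weighted graphs agree. By equilibrium, their difference has constant weight along each vertical line or ray. This weight is zero because the graphs are compact.
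\end{proof}

\subsection{Two estimates}

The first estimate bounds the labels. It rests on the monotonicity formula for stationary networks~\cite{AA}.

\begin{lemma}\label{lem:mass}
Let $\rho_0=\frac14\min_vr_v$. Every label $A$ of a spectral network representing $E$ satisfies $|Z(A)|\le|Z_X(E)|/\rho_0$.
\end{lemma}

\begin{proof}
Let $m(q,\rho)$ be the weighted length in the open ball of radius $\rho$ about $q$. Suppose either that $q$ is marked and $\rho\le2\rho_0$, or that $\rho\le\rho_0$ and the ball contains no marked point. The ball is then a flat cone with apex $q$. Integrate the tangential derivative of the radial vector field along the edges. By Lemma~\ref{lem:length} the interior boundary terms cancel, so $m\le\rho\,\del m/\del\rho$ for almost every $\rho$. Thus $m(q,\rho)/\rho$ is non-decreasing.

Let $q$ be an interior point of the edge labeled $A$, at distance $\rho$ from the nearest marked point $p$. If $\rho\ge\rho_0$, then $|Z(A)|\le m(q,\rho_0)/\rho_0$. Otherwise
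\[
|Z(A)|\le m(q,\rho)/\rho\le m(p,2\rho)/\rho\le m(p,2\rho_0)/\rho_0.
\]
In both cases the numerator is at most $|Z_X(E)|$.
\end{proof}

The second estimate bounds the number of vertices. It concerns one strip at a time.

\begin{defn}
Let $U$ be torsion-free. A family of filtrations of $U$ over a compact interval is \emph{piecewise parabolic} if it is given by data (B1) and (B2) with torsion-free labels satisfying~\eqref{eq:parabola}. It is a \emph{spectral path} if it is also balanced at each interior subdivision point.
\end{defn}

\begin{lemma}\label{lem:Phi}
For a spectral path, write $y_a=t_a'$ and put
\[
\Phi(x)=\sum_{a<b}R_aR_b\,|y_a(x)-y_b(x)|.
\]
\begin{enumerate}
\item At a subdivision point, the total rank of the sheets with given values of $t_a$ and $y_a$ is the same on both sides.
\item $\Phi$ is continuous, piecewise linear and convex. Away from finitely many points,
\begin{equation}\label{eq:slope}
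\Phi'=\sum_{y_a>y_b}(R_aD_b-R_bD_a).
\end{equation}
\item Over an open interval on which $\Phi$ is affine, the set of polynomials $\{t_a\}$ does not change.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by taking ranks in~\eqref{eq:vertex}. It implies that $\Phi$ is continuous. Formula~\eqref{eq:slope} holds because $y_a'=-D_a/R_a$.

Fix an interior point $x_0$. Group the sheets on each side according to the values $Y_1>\dots>Y_k$ of $y_a(x_0)$. The $g$th group has the same total rank $R^g>0$ on both sides. Let $D^g_-$ and $D^g_+$ be its total degrees on the left and on the right. By~\eqref{eq:T}, the number
\[
\tau_g=\sum_{g'\le g}(D^{g'}_--D^{g'}_+)
\]
is the total degree of the vertical labels between $Y_g$ and $Y_{g+1}$. These are torsion, so $\tau_g\ge0$, while $\tau_k=0$. Summation by parts in~\eqref{eq:slope} gives
\[
\Phi'(x_0^+)-\Phi'(x_0^-)=\sum_{g<k}\tau_g\,(R^g+R^{g+1})+\sum R_aR_b|\mu_a-\mu_b|,
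\]
where the last sum runs over the pairs $a<b$ lying on the same side and in the same group. This is non-negative, which proves (2).

If it vanishes, then $D^g_-=D^g_+$ for all $g$, and all the sheets of the $g$th group, on both sides, have the same slope. By (1), each sheet on one side then shares $t$, $t'$ and $t''$ with a sheet on the other side. This proves (3).
\end{proof}

\section{A review of spaces of filtrations}

\begin{convention}\label{conv:discrete}
Call $\sigma$ \emph{discrete} if, after multiplying $Z$ by a positive constant, both $R$ and the pairing $R(\alpha)D(\beta)-R(\beta)D(\alpha)$ are integer-valued on $\Lambda$. Such a rescaling does not change the spectral networks. Until Section~\ref{sec:general} we assume that $\sigma$ is discrete and has been so rescaled.
\end{convention}

Let $U$ be torsion-free. Its saturated subobjects form a modular lattice, namely the lattice of subobjects of $U$ in $\cA/\cP(1)$. The meet is the intersection and the join is the saturated sum. On this lattice $R$ is modular, strictly increasing and integer-valued. The degree is bounded above, and it is supermodular:
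\[
D(K\vee K')+D(K\cap K')\ge D(K)+D(K').
\]

\begin{notation}
Let $\Fil(U)$ be the set of filtrations of $U$ by saturated subobjects. Put
\begin{gather*}
\tr F=\sum_tt\,R(\gr^tF),\qquad \deg F=\sum_tt\,D(\gr^tF),\\
\dist(F,H)^2=\sum_{s,t}(s-t)^2R(\gr_F^s\gr_H^tU).
\end{gather*}
Let $|F|$ be the distance from $F$ to the filtration whose only jump is $0$. A filtration with a single jump is \emph{trivial}. If all the jumps of $F$ exceed $-B$, then
\begin{equation}\label{eq:levels}
\deg F=\int_{-B}^\infty D(F^{\ge t})\,dt-B\,D(U),
\end{equation}
and likewise for $\tr F$ with $R$ in place of $D$.
\end{notation}

The following is essentially contained in~\cite{Cornut}. We recall the proof.

\begin{prop}\label{prop:building}
\leavevmode
\begin{enumerate}
\item If $\dist(F,H)\le\epsilon$, then $F^{\ge t+\epsilon}\subset H^{\ge t}$ for all $t$. Conversely, if this holds in both directions, then $\dist(F,H)^2\le\epsilon^2R(U)$.
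\item $\Fil(U)$ is a complete CAT(0) space. The geodesic from $F_0$ to $F_1$ is
\[
F_\lambda^{\ge t}=\bigvee_{(1-\lambda)s_0+\lambda s_1\ge t}F_0^{\ge s_0}\cap F_1^{\ge s_1}.
\]
\item Along geodesics, $\tr$ is affine and $\deg$ is concave. Moreover, $\deg$ is upper semicontinuous and is bounded above on bounded sets.
\end{enumerate}
\end{prop}

\begin{proof}
Two finite chains in a modular lattice generate a finite distributive sublattice, which is the lattice of down-sets of a finite poset. Filtrations with steps in this sublattice are the order-reversing real functions on the poset. On this convex cone, $\dist$ is a Euclidean metric with positive integer weights, $\tr$ is linear, and $F_\lambda$ is a straight segment. This proves (1).

For any supermodular function $\gamma$, the function $F\mapsto\sum_tt(\gamma(F^{\ge t})-\gamma(F^{>t}))$ is concave on the cone~\cite{Lovasz}. Taking $\gamma=D$ shows that $\deg$ is concave. For a third filtration $H$, the function $\gamma(K)=\tr(H|_K)$ is supermodular, because each $K\mapsto R(K\cap H^{\ge t})$ is. With this choice we find that $|H|^2+|F|^2-\dist(H,F)^2$ is concave in $F$. Equivalently,
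\[
\dist(H,F_\lambda)^2\le(1-\lambda)\dist(H,F_0)^2+\lambda\dist(H,F_1)^2-\lambda(1-\lambda)\dist(F_0,F_1)^2 .
\]
This is the CAT(0) inequality. Since the left side is non-negative, optimizing over $\lambda$ also gives the triangle inequality.

By (1), the jumps of a Cauchy sequence $F_n$ converge when listed in order with multiplicity $R$. For any $t$ other than the limits, $F_n^{\ge t}$ is eventually constant. This gives completeness. The last assertions of (3) now follow from~\eqref{eq:levels} and Fatou's lemma, since $D$ is bounded above.
\end{proof}

\begin{remark}\label{rem:products}
We will use two product decompositions, both immediate from the formulas.

First, filtrations having a given $K\subset U$ as a step form a subset of $\Fil(K)\times\Fil(U/K)$. On it, $\dist$ is the product metric and $\deg$ is the sum of the two degrees.

Second, every $F$ is uniquely the translate of a filtration $F^\circ$ of trace zero by a constant $\bar t$. The metric is the product of $\dist$ on the $F^\circ$ and $R(U)\,d\bar t^{\,2}$, and $\deg F=\deg F^\circ+\bar t\,D(U)$.
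\end{remark}

\section{The energy}\label{sec:energy}

\begin{defn}
The \emph{kinetic energy} and the \emph{action} of a continuous path $F:[\alpha,\beta]\to\Fil(U)$ are
\[
\Kin(F)=\sup\sum_k\frac{\dist(F(x_{k-1}),F(x_k))^2}{2(x_k-x_{k-1})},\qquad S(F)=\Kin(F)-\int_\alpha^\beta\deg F\,dx,
\]
the supremum being taken over all partitions. The path is \emph{harmonic} if, on every compact subinterval of $(\alpha,\beta)$, its action is finite and minimal among continuous paths with the same endpoints.
\end{defn}

The sums defining $\Kin$ increase under refinement. So $\Kin$ is additive over subintervals and over products, and on a piecewise parabolic path it equals $\frac12\sum_a\int R_a(t_a')^2$. By Proposition~\ref{prop:building}, $S$ takes values in $(-\infty,\infty]$, is lower semicontinuous for uniform convergence, and is convex along pointwise geodesics.

\begin{defn}
Let $E\in\cB$ have torsion-free terms. An \emph{admissible family} consists of continuous paths $F_v:I_v\to\Fil(E_v)$ such that every map $\delta$ of $E$ preserves the filtrations at the endpoints. Its \emph{energy} is
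\[
\cE(F)=\sum_v\Bigl(S(F_v)-\frac{u_v}2\bigl(\tr F_v(-r_v/2)+\tr F_v(r_v/2)\bigr)\Bigr).
\]
\end{defn}

By Proposition~\ref{prop:building}, admissible families are closed under uniform limits and under pointwise geodesics, and $\cE$ is convex and lower semicontinuous.

\subsection{Existence of a minimizer}

\begin{prop}\label{prop:min}
If $E$ is $\Theta$-semistable, then $\cE$ attains its infimum, which is finite and at most $0$.
\end{prop}

\begin{proof}
The constant family with the single jump $0$ has energy $0$. Write $\Kin(F)=\sum_v\Kin(F_v)$. Since $\Theta(E)=0$, formula~\eqref{eq:levels} gives
\begin{equation}\label{eq:energy}
\cE(F)=\Kin(F)-\int_\RR\Theta_t\,dt,
\end{equation}
where
\[
\Theta_t=\sum_v\Bigl(\int_{I_v}D(F_v^{\ge t}(x))\,dx+\frac{u_v}2\sum_\pm R\bigl(F_v^{\ge t}(\pm r_v/2)\bigr)\Bigr).
\]
The function $\Theta_t$ is bounded above by a constant depending only on $E$.

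Let $J(F)\subset\RR$ be the set of all jumps of all the $F_v(x)$. By Proposition~\ref{prop:building}(1), it is a union of $\sum_vR(E_v)$ intervals, each of length at most $C\sqrt{\Kin(F)}$. For $t\notin J(F)$, the objects $F_v^{\ge t}(x)$ do not depend on $x$. They therefore form a subobject $K\subset E$, and $\Theta_t=\Theta(K)\le0$. Hence
\[
\cE(F)\ge\Kin(F)-C'\sqrt{\Kin(F)}.
\]
So $\cE$ is bounded below, and $\Kin$ is bounded on $\{\cE\le1\}$.

If $J(F)$ has a gap of length greater than $1$, shorten it to length $1$ by lowering all the jumps above it. This preserves admissibility and $\Kin$, and by~\eqref{eq:energy} it does not increase $\cE$. Translating all the jumps does not change $\cE$. So there is a constant $B$ such that, for $\inf\cE<c\le1$, the set
\[
\cS_c=\{F:\cE(F)\le c,\ J(F)\subset[-B,B]\}
\]
is non-empty.

Give admissible families the metric $(\sum_v\int\dist^2dx)^{1/2}$, which satisfies the CAT(0) inequality. Each $\cS_c$ is bounded and convex. It is also complete: the bound on $\Kin$ makes it equicontinuous, so its Cauchy sequences converge uniformly. Let $c$ decrease to $\inf\cE$. By the CAT(0) inequality, the points of the $\cS_c$ nearest to a fixed base point form a Cauchy sequence. Its limit is a minimizer.
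\end{proof}

\subsection{The first variation}

\begin{lemma}\label{lem:variation}
A harmonic path that is piecewise parabolic near an interior point is balanced there. A minimizer of $\cE$ that is piecewise parabolic on every $I_v$ is balanced at the marked points.
\end{lemma}

\begin{proof}
We verify the criterion of Lemma~\ref{lem:balanced}. Fix the junction, a level $t$, a saturated subcomplex $K\subset G$, and $\epsilon>0$. For small $\ell>0$ we build a competitor. At the junction, refine the filtration by the preimage of $K$, and move the jump of $K$ from $t$ to $t+\ell\epsilon$. The maps $\delta$ still preserve the filtrations. On each side, join the new filtration by a geodesic to the value of the old path at distance $\ell$ from the junction.

On each side, both the old and the new path take values in filtrations with steps in a finite lattice independent of $\ell$. On these filtrations $\deg$ is Lipschitz. Both paths stay within $O(\ell)$ of the old filtration at the junction, so $\int\deg$ changes by $O(\ell^2)$. The kinetic energy changes by
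\[
\frac\ell2\sum_aR(K_a)\bigl((\del t_a-\epsilon)^2-(\del t_a)^2\bigr)+O(\ell^2).
\]
At a marked point, the boundary term of $\cE$ changes by $-\ell\epsilon\sum_aR(K_a)u_v/2$, where $X_v$ is the strip containing the sheet $a$. By~\eqref{eq:height}, the total change in either case is
\[
-\ell\epsilon\,w(K)+\frac{\ell\epsilon^2}2\sum_aR(K_a)+O(\ell^2).
\]
This is non-negative by minimality. Letting first $\ell$ and then $\epsilon$ tend to zero gives $w(K)\le0$. When $K=G$ we may also take $\epsilon<0$, so $w(G)=0$.
\end{proof}

\section{Regularity of harmonic paths}\label{sec:regularity}

The goal of this section is to prove the following.

\begin{theorem}\label{thm:regularity}
Let $\sigma$ be discrete. Every harmonic path on a compact interval is a spectral path. In particular, its flag changes only finitely many times.
\end{theorem}

\begin{cor}\label{cor:discrete}
Let $\sigma$ be discrete. Every $\Theta$-semistable object with torsion-free terms is represented by a spectral network of phase $\frac12$ with $\cE\le0$.
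\end{cor}

\begin{proof}
Take a minimizer from Proposition~\ref{prop:min}. Each $F_v$ is harmonic, hence a spectral path. By Lemma~\ref{lem:variation} the resulting brane is also balanced at the marked points.
\end{proof}

\subsection{Splitting and trivial values}

Fix a harmonic path $F:[\alpha,\beta]\to\Fil(U)$, and let $N=R(U)$. List the jumps of $F(x)$ with multiplicity $R$ as
\[
e_1(x)\ge\dots\ge e_N(x).
\]
These are continuous functions.

\begin{lemma}\label{lem:split}
Suppose that $e_k>e_{k+1}$ on $(\alpha,\beta)$. Then $K=F^{\ge e_k(x)}(x)$ does not depend on $x\in(\alpha,\beta)$, and the induced paths in $\Fil(K)$ and $\Fil(U/K)$ are harmonic on $[\alpha,\beta]$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:building}(1), $K$ is locally constant and the induced paths $F'$, $F''$ are continuous on $[\alpha,\beta]$. Work on a compact subinterval of $(\alpha,\beta)$, where $e_k-e_{k+1}$ has a positive lower bound. Let $H$ be a competitor for $F'$, and let $F'_\lambda$ be the pointwise geodesic from $F'$ to $H$. For small $\lambda$, the jumps of $F'_\lambda$ stay above those of $F''$, so the two together define a competitor for $F$. The action is additive by Remark~\ref{rem:products}. Hence $S(F'_\lambda)\ge S(F')$, and convexity gives $S(H)\ge S(F')$. The same argument applies to $F''$.
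\end{proof}

\begin{lemma}\label{lem:trivial}
The mean $\bar t=\tr F/N$ satisfies $\bar t\,''=-\mu(U)$. If $F$ is trivial at three interior points $x_1<x_2<x_3$, then $U$ is semistable and $F$ is trivial on $[x_1,x_3]$.
\end{lemma}

\begin{proof}
By Remark~\ref{rem:products},
\[
S(F)=S(F^\circ)+\int\Bigl(\frac N2(\bar t\,')^2-D(U)\,\bar t\Bigr)dx,
\]
and each summand is minimized separately. This gives the equation for $\bar t$.

Let $\kappa\in[0,\infty)$ be the supremum of $\deg H$ over all $H$ with $\tr H=0$ and $|H|\le1$. Put $\rho=|F^\circ|$, so that $\rho(x_1)=\rho(x_3)=0$. On $[x_1,x_3]$ we have
\[
S(F^\circ)\ge\int\bigl(\tfrac12(\rho')^2-\kappa\rho\bigr)\,dx .
\]
Among functions vanishing at both endpoints, the right side has the unique minimizer $\rho_*=\frac\kappa2(x-x_1)(x_3-x)$. Its minimum is approached by the actions of the competitors $\rho_*H$, obtained by scaling the jumps of $H$, as $\deg H\to\kappa$. Hence $\rho=\rho_*$.

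Since $\rho(x_2)=0$, we conclude that $\kappa=0$ and $\rho=0$. Applying $\kappa=0$ to two-step filtrations shows that $U$ is semistable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regularity}}

By Lemma~\ref{lem:variation}, it is enough to prove that $F$ is piecewise parabolic. We use induction on $N$, the case $N=0$ being empty. By compactness and symmetry, it suffices to treat a short interval to the right of a given point, which we take to be $0$.

Lemma~\ref{lem:split} and the inductive hypothesis give the following principle.
\begin{quote}
$(*)$ If $e_k>e_{k+1}$ on the interior of a compact interval, for some fixed $k$, then $F$ is piecewise parabolic on that interval.
\end{quote}
So we may assume that $F(0)$ is trivial. If $F$ is also trivial along a sequence decreasing to $0$, then Lemma~\ref{lem:trivial} shows that near $0$ it has a single sheet, which satisfies~\eqref{eq:parabola}. We may therefore assume that $F$ is non-trivial on $(0,\epsilon)$. By $(*)$ and Lemma~\ref{lem:variation}, $F$ is then a spectral path on every compact subinterval of $(0,\epsilon)$. It remains to show that the subdivision points do not accumulate at $0$.

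\emph{The velocities converge.} Put $\Sigma_k=e_1+\dots+e_k$. Between subdivision points, $-\Sigma_k''$ is a convex combination of the degrees of two consecutive steps of the flag. So $\Sigma_k''\ge-C$, for a constant $C$ depending only on $U$.

At a subdivision point, consider the functions $e_j$ that take a given value there. By Lemma~\ref{lem:Phi}(1), their left and right derivatives form the same multiset. As $j$ increases, the left derivatives increase and the right derivatives decrease. So $\Sigma_k'$ can only jump upward, and $\Sigma_k+Cx^2/2$ is convex on $(0,\epsilon)$.

Thus $\Sigma_k'$ has a limit in $[-\infty,\infty)$ as $x\to0$. The limit is finite: we have $\Sigma_k\ge k\bar t$, with equality at $0$, and $\bar t$ is a polynomial. Hence each $e_k'$ has a finite limit $Y_k$, and
\[
e_k(x)=\bar t(0)+Y_kx+o(x).
\]

\emph{Distinct velocities.} If $Y_k>Y_{k+1}$ for some $k$, then $e_k>e_{k+1}$ for all small $x>0$, and $(*)$ applies.

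\emph{Equal velocities.} If all the $Y_k$ are equal, then the function $\Phi$ of Lemma~\ref{lem:Phi} tends to $0$ as $x\to0$. It is non-negative and convex, so $\Phi'\ge0$. By~\eqref{eq:slope} and Convention~\ref{conv:discrete}, $\Phi'$ is integer-valued. A non-decreasing function on $(0,\epsilon)$ with non-negative integer values is constant near $0$, so $\Phi$ is affine near $0$.

By Lemma~\ref{lem:Phi}(3), the jumps near $0$ are then given by a fixed finite set of polynomials. There are at least two of these, because $F$ is non-trivial, and they are pairwise different at all small $x>0$. So $(*)$ applies again. This completes the proof. \qed

\section{The general case}\label{sec:general}

We now drop the assumption that $\sigma$ is discrete. Fix an adapted stability condition $(Z_X,\cQ)$.

\begin{theorem}\label{thm:stable}
Every stable object $E\in\cQ(\frac12)$ is represented by a spectral network of phase $\frac12$.
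\end{theorem}

\subsection{Discrete approximations}

Choose rational functionals $R_j\to R$ and $D_j\to D$ on $\Lambda$, such that $R_j$ vanishes on $\{\alpha\in\Lambda:R(\alpha)=0\}$. This is possible because the annihilator of that sublattice is a rational subspace containing $R$. Let $\Theta_j$ be defined by $R_j$ and $D_j$. Since $\Theta_j(E)\to0$ and $\sum_vr_vR(E_v)>0$, we may add to $D_j$ a real multiple of $R_j$, tending to zero, so that $\Theta_j(E)=0$. This does not change the pairing in Convention~\ref{conv:discrete}.

By (S1) we obtain discrete stability conditions $\sigma_j\to\sigma$, with central charges $Z_j=-D_j+iR_j$. We also obtain deformations of $(Z_X,\cQ)$ with central charges $\sum z_vZ_j(E_v)$, and these are adapted to $\sigma_j$ for large $j$. By (S2), $E$ remains stable, and its phase is $\frac12$ because $\Theta_j(E)=0$.

By Lemma~\ref{lem:king} and Corollary~\ref{cor:discrete}, $E$ is represented by a spectral network $F^j$ for $\sigma_j$ with $\cE(F^j)\le0$. We present $F^j$ so that distinct sheets over a subinterval have distinct polynomials.

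\begin{lemma}\label{lem:labels}
For large $j$, the labels of $F^j$ are $\sigma$-semistable, and their classes lie in a finite set independent of $j$. With respect to $\sigma$, the brane $F^j$ is torsion-free and balanced.
\end{lemma}

\begin{proof}
Let $A$ be a label of $F^j$. Its Harder--Narasimhan factors $A^{(k)}$ for $\sigma$ have phases within $\epsilon_j$ of its $\sigma_j$-phase, where $\epsilon_j\to0$. So for large $j$,
\[
\sum_k\|[A^{(k)}]\|\le C\sum_k|Z(A^{(k)})|\le2C|Z(A)|\le2C|Z_j(A)|+2C\|Z-Z_j\|\sum_k\|[A^{(k)}]\| .
\]
By Lemma~\ref{lem:mass}, $|Z_j(A)|$ is bounded independently of $j$ and $A$. Hence the classes of $A$ and of the $A^{(k)}$ lie in a fixed finite set.

The possible $\sigma$-phases of these classes, together with the integers, form a discrete periodic subset of $\RR$. So for large $j$ there is only one factor $A^{(k)}$. For the same reason, its phase is $1$ if $A$ is a vertical label, and lies in $[0,1]$ if $A$ labels a sheet. In the latter case $R_j(A)\ne0$. Therefore $R(A)\ne0$, and $A$ is torsion-free.
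\end{proof}

\begin{lemma}\label{lem:bounded}
The $F^j$ can be chosen so that the number of subintervals, the number of sheets, and the coefficients of all the polynomials are bounded independently of $j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:labels}, the $R_j$-ranks of the sheets have a positive lower bound, and their slopes are bounded. So the number of sheets over any point is bounded.

Apply Lemma~\ref{lem:Phi} for $\sigma_j$. The slope~\eqref{eq:slope} depends only on the list of classes of the sheets and the ordering of the $y_a$. So it takes a bounded number of values, and by convexity $\Phi$ has a bounded number of corners. Between two corners, the jumps are given by a fixed set of quadratic polynomials of bounded cardinality. The flag can change only where two of these meet. This bounds the number of subintervals needed.

Now use~\eqref{eq:energy} for $\sigma_j$. The function $\Theta_t$ is bounded above uniformly in $j$, since each step of a flag is an extension of boundedly many labels. It is non-positive off $J(F^j)$. As $\cE(F^j)\le0$, we get
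\[
\Kin(F^j)\le C\,\operatorname{length}J(F^j)\le C\sum_a\int|t_a'|\,dx\le C'\sqrt{\Kin(F^j)}.
\]
So $\Kin(F^j)$ and the length of $J(F^j)$ are bounded. On each $I_v$, the function $\max_a|t_a'|$ is continuous by Lemma~\ref{lem:Phi}(1), and it is uniformly Lipschitz because the $t_a''$ are bounded. Its $L^2$-norm is bounded, so it is uniformly bounded.

Finally, $J(F^j)$ has a bounded number of components. Shorten its gaps and translate, as in the proof of Proposition~\ref{prop:min}. This changes no edge and no label, and it bounds the $t_a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

Define the \emph{type} of $F^j$ to consist of the following data:
\begin{itemize}
\item the number of subintervals of each $I_v$, and the list of classes of the sheets over each of them;
\item at each junction, all equalities and inequalities among the values $t_a$, and among the numbers $0$ and $\pm\eta_a$.
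\end{itemize}
By Lemmas~\ref{lem:labels} and~\ref{lem:bounded}, only finitely many types occur. Pass to a subsequence along which the type is constant and the subdivision points and polynomials converge.

Fix one large index $j_0$. Let $\widetilde F^j$ have the \emph{flags} of $F^{j_0}$, but the \emph{subdivision points and polynomials} of $F^j$. Conditions (B2) and (B3) and the objects~\eqref{eq:T} depend only on the flags and the type. So $\widetilde F^j$ is a brane representing $E$, with the same labels as $F^{j_0}$. It is torsion-free and balanced with respect to $\sigma$. From here on, all subobjects and ranks refer to $\sigma$.

Define $F$ by using these fixed flags with the limiting subdivision points and polynomials, discarding the subintervals whose lengths tend to zero. The labels of its sheets are semistable, and
\[
t_a''=\lim_j\bigl(-D_j(A_a)/R_j(A_a)\bigr)=-\mu(A_a).
\]
It remains to check that $F$ is a balanced brane.

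Fix a junction of $F$, and consider the junctions of $\widetilde F^j$ that converge to it. Let $t$ be a number that is not the limiting value of any sheet at any of them. For large $j$, no sheet crosses the level $t$ near these junctions, so the step $\widetilde F^{j,\ge t}$ is constant along the shrinking subintervals. Hence (B2) and (B3) hold for $F$.

Now fix any level $t$, with associated objects $G_h$, and let $K\subset G$ be a subcomplex. By the previous paragraph, for large $j$ the sheets of $\widetilde F^j$ whose values near the junction tend to $t$ filter the same objects $G_h$. So $K$ induces a subcomplex at each junction and level of $\widetilde F^j$ converging to the given ones. By Lemma~\ref{lem:balanced}, each of these subcomplexes has $w\le0$. We add up these inequalities.

A sheet over a shrinking subinterval contributes $R(K_a)\,\del t_a$ at each of its two ends. The total is $-R(K_a)\Delta y_a$, which tends to zero because $t_a''$ is bounded. At a marked point, the constants in~\eqref{eq:height} contribute $R(K_h)u_v/2$ on the side $h$, just as they do for $F$. The remaining terms come from the surviving sheets, and they converge to the corresponding terms for $F$. Therefore $w(K)\le0$ for $F$. When $K=G$ all the inequalities are equalities, so $w(G)=0$.

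By Lemma~\ref{lem:balanced}, $F$ is balanced. Hence it is a spectral network of phase $\frac12$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Take the adapted stability condition of Proposition~\ref{prop:adapted}. By Convention~\ref{conv:half} we may assume that $\phi=\frac12$. The implication $(2)\Rightarrow(1)$ follows from Proposition~\ref{prop:easy} and Lemma~\ref{lem:king}. Uniqueness of the weighted graph is Proposition~\ref{prop:unique}.

For $(1)\Rightarrow(2)$, we use induction on the length of $E$ in $\cQ(\frac12)$. The stable case is Theorem~\ref{thm:stable}. Otherwise there is an exact sequence
\[
0\to E'\to E\to E''\to0
\]
in $\cQ(\frac12)$, hence in $\cB$, whose outer terms are represented by spectral networks. Pass to a common subdivision, and add a constant to the polynomials for $E'$ so that they exceed all those for $E''$. Filter each $E_v$ by the steps of $E'_v$, followed by the preimages of the steps of $E''_v$. This is a brane representing $E$, and its labeled edges are those of the two networks. So it is a spectral network. \qed

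\subsection{Proof of Corollary~\ref{cor:disk}}

Apply Theorem~\ref{thm:main} to the surface of Example~\ref{ex:polygon}. All edges lie in the strips, so a spectral network maps to a finite weighted graph in $\CC$. By Lemma~\ref{lem:length}, this graph is in equilibrium away from $p_0,\dots,p_n$. A point of equilibrium cannot be an extreme point of the convex hull of the graph. So the graph lies in $\Pi$. \qed

\end{document}
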